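\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Id}{Id}

\title{Proof of the Erd\H{o}s--Milner--Rado conjecture on weak sunflowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
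\maketitle

\begin{abstract}
In 1974, Erd\H{o}s, Milner and Rado conjectured that, for some constant $C$, among any $C^n$ sets of size $n$ there are three whose pairwise intersections have equal size. We prove this conjecture and its extension to any number of sets: every family of more than $k^{Cn}$ sets of size $n$ contains $k$ sets whose pairwise intersections have equal size. This is best possible up to the absolute constant $C$.
\end{abstract}

\section{Introduction}

Distinct sets $A_1,\ldots,A_k$ form a \emph{$k$-sunflower} if the intersections $A_i\cap A_j$ with $i\ne j$ are all equal. They form a \emph{weak $k$-sunflower}, or weak $\Delta$-system, if these intersections all have the same size. For either notion one can ask how large a family avoiding it can be, in terms of the size of the ground set or in terms of the size of its members. This gives four classical problems, surveyed in~\cite{chunggraham,kostochka}.

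The two problems with a bounded ground set are due to Erd\H{o}s and Szemer\'edi~\cite{es}, who predicted that such a family of subsets of $[n]$ is exponentially smaller than $2^n$. Frankl and R\"odl~\cite{fr} confirmed this for weak sunflowers in 1987; see Naslund~\cite{naslund} for a stronger estimate when $k=3$. For sunflowers of arbitrary size it was confirmed very recently by Buci\'c, He and Lee~\cite{bhl}, with the polynomial method. As they point out, their bounds depend heavily on the size of the alphabet, and removing this dependence is what the uniform problem requires.

The two uniform problems are older. The Erd\H{o}s--Rado conjecture~\cite{er} asserts that a family of $n$-element sets with no $k$-sunflower has at most $C_k^n$ members, whatever the ground set. Erd\H{o}s, Milner and Rado~\cite{emr} conjectured the same for weak sunflowers, already for $k=3$. Colouring each pair of sets by the size of its intersection and applying Ramsey's theorem gives a bound of $O(n!)$ when $k=3$. This argument cannot give an exponential bound, since a recent construction of OpenAI shows that the multicolour Ramsey number of the triangle is superexponential (see~\cite{steiner}). Axenovich, Fon-Der-Flaass and Kostochka~\cite{afk} obtained $(n!)^{1/2+o(1)}$. To our knowledge, the best published bound is $O(k\log n)^n$, inherited from the work of Alweiss, Lovett, Wu and Zhang~\cite{alwz} on sunflowers and its refinements~\cite{rao,bcw}. Exponential bounds are known under extra hypotheses, such as bounded VC-dimension~\cite{gwxz}.

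We prove the Erd\H{o}s--Milner--Rado conjecture, with the right dependence on $k$.

\begin{thm}\label{thm:set}
There is an absolute constant $C$ such that, for all $k\ge3$ and $n\ge1$, every family of $n$-element sets with no weak $k$-sunflower has at most $k^{Cn}$ members.
\end{thm}

The edge sets of the root-to-leaf paths in a complete $(k-1)$-ary tree of depth $n$ give $(k-1)^n$ sets with no weak $k$-sunflower. So the largest such family has size $k^{\Theta(n)}$, uniformly in $k$ and $n$.

\section{Proof ideas}\label{sec:ideas}

Sets of equal size form a weak sunflower exactly when their indicator vectors are equidistant; this viewpoint is also used in~\cite{naslund}. Most of our argument applies to arbitrary points of Euclidean space, once distances are rounded.

\begin{defn*}
For $h>0$, an \emph{$(h,k)$-simplex} is a set of $k$ distinct points $x_1,\ldots,x_k\in\RR^d$ for which the \emph{colour} $\lfloor |x_i-x_j|^2/h\rfloor$ is the same for all $i\neq j$.
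\end{defn*}

\begin{thm}\label{thm:points}
There is an absolute constant $C$ such that, for all $k\ge3$, $d\ge1$ and $0<h\le1$, every subset of the unit ball of $\RR^d$ with no $(h,k)$-simplex has at most $\exp(k^C/h)$ points.
\end{thm}

The tree above shows that the dependence on $h$ is optimal. Theorem~\ref{thm:points} with $h=1/n$ already proves the conjecture. The better dependence on $k$ in Theorem~\ref{thm:set} takes one more step, given in Section~\ref{sec:sets}.

In the proof of Ramsey's theorem one repeatedly passes to the neighbourhood of a point in a popular colour. With $q$ colours this loses a factor $q^{kq}$. We look for a measure on the points, and a short interval of colours, that remains popular in every subset which is not too small. For a measure with mean zero, the inner product of two independent points has standard deviation $\sigma$, the Hilbert--Schmidt norm of the covariance matrix. The natural interval has length about $\sigma$. This works when $\sigma$ is bounded, but for large $\sigma$ it fails by a factor $\log\sigma$. We recover this factor by showing that, for a suitable measure, the inner product is Gaussian down to scale $\sigma^{0.99}$.

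To find the measure, we observe a random point through Gaussian noise. This is Eldan's stochastic localization~\cite{eldan}, in the form given by El Alaoui and Montanari~\cite{em}. We maximize the entropy of the point minus the information revealed by the observations. The maximizer is \emph{regular}: an observation reveals only a small part of any information about the point. This step plays the role of passing to a spread link in~\cite{alwz}, and costs only an exponential factor.

Now consider how far the conditional mean of the point moves as we observe it. If it moves a bounded distance, we are in the bounded case. Otherwise, regularity says that much of the movement is caused by the noise. The Poincar\'e inequality then shows that a large part of the conditional covariance persists over time. From this we extract a second regular measure, with large $\sigma$, whose observations are close to Gaussian. A Hermite expansion turns this closeness into the local limit theorem that we need. In that last step, positivity of coefficients converts an upper bound into a two-sided estimate, an idea also central to the work of Kelley and Meka~\cite{km}.

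\section{Regular measures}\label{sec:regular}

Logarithms are natural, and all implicit constants are absolute. The letters $\mu,\nu,\pi$ denote finitely supported probability measures on $\RR^d$. We write $m_\mu$ for the mean of $\mu$, $\Sigma_\mu$ for its covariance matrix, and $\mu_A$ for $\mu$ conditioned on $A$. Matrices carry the Hilbert--Schmidt norm and inner product, and $\sigma_\mu=\|\Sigma_\mu\|$. The variance of a random vector or matrix is the sum of the variances of its entries, and $\sd$ denotes standard deviation. We write $H$ for entropy and $D$ for relative entropy, and often use that
\begin{equation}\label{eq:logplus}
\EE_P\log^+(dP/dQ)\le \KL PQ+1 .
\end{equation}

\subsection{Gaussian observations}

Let $x\sim\mu$, let $(W_t)$ be an independent standard Brownian motion in $\RR^d$, and put $Y_t=tx+W_t$. Let $P_t^\mu$ be the law of $Y_t$. Its density with respect to $\gamma_t=N(0,t\Id)$ is
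$$
L_t^\mu(z)=\EE_{x\sim\mu}\exp\bigl(\ip xz-t|x|^2/2\bigr).
$$
Let $I_\mu(t)$ be the mutual information of $x$ and $Y_t$, and define
$$
a_t=\EE[x\mid Y_t],\qquad S_t=\Cov(x\mid Y_t),\qquad u_\mu(t)=\EE|a_t-m_\mu|^2,\qquad K_\mu(t)=\KL{P^\mu_t}{\gamma_t}.
$$
As functions of $Y_t$, we have $a_t=\nabla\log L_t^\mu$ and $S_t=\nabla^2\log L_t^\mu$. Given $Y_t$, the path $(Y_s)_{s\le t}$ is a Brownian bridge independent of $x$, whatever the law of $x$. In particular $(a_t)$ is a martingale. We use the standard identities (see~\cite{eldan,em,gsv})
\begin{equation}\label{eq:immse}
u_\mu'(t)=\EE\|S_t\|^2,\qquad
K_\mu(t)=\frac t2\,\EE|x|^2-I_\mu(t)=\frac12\int_0^t\bigl(|m_\mu|^2+u_\mu(s)\bigr)\,ds .
\end{equation}
Comparing $a_{t+\delta}$ with the estimator $(Y_{t+\delta}-Y_t)/\delta$ of $x$ gives
\begin{equation}\label{eq:cap}
\EE[S_{t+\delta}\mid Y_t]\preceq \Id/\delta .
\end{equation}

We also need three classical Gaussian inequalities; see~\cite{bgl}. The first is the Poincar\'e inequality: the variance of a smooth functional of $W$ is at most the expected squared Cameron--Martin norm of its gradient. The second is entropy contraction: for $s\le t$ and any law $R$,
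\begin{equation}\label{eq:lsi}
\KL{R*\gamma_{t-s}}{\gamma_t}\le \frac st\,\KL R{\gamma_s}.
\end{equation}
The third is Nelson's inequality. If the pairs $(Z_i,Z_i')$ are independent and Gaussian, each with squared correlation at most $\varepsilon$, then $\|\EE[g(Z)\mid Z']\|_2\le\|g(Z)\|_{1+\varepsilon}$ for every $g$.

\subsection{Finding regular measures}

For $0<t\le1/2$, put $\eta(t)=\min\{j^22^{-j}: j\in\mathbb Z,\ j\ge1,\ 2^{-j}\ge t\}$. Thus $\eta(t)\le1/2$ and $\eta(t)=O(t\log^2(1/t))$.

\begin{defn*}
A measure $\mu$ is \emph{regular} if every measure $\nu$ on $\supp\mu$ satisfies
$$
|m_\nu-m_\mu|^2\le\KL\nu\mu
\qquad\text{and}\qquad
\KL{P_t^\nu}{P_t^\mu}\le\eta(t)\,\KL\nu\mu\quad\text{for all }0<t\le1/2 .
$$
It is \emph{$\Lambda$-regular} if the law of $x/\sqrt\Lambda$, for $x\sim\mu$, is regular.
\end{defn*}

Dividing $x$ by $\sqrt\Lambda$ replaces $\sigma_\mu$ by $\sigma_\mu/\Lambda$ and $u_\mu(t)$ by $u_\mu(t/\Lambda)/\Lambda$.

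Apply the definition to $\nu=(1+\varepsilon\varphi)\mu$, where $\varphi$ has mean zero, and let $\varepsilon\to0$. We get $|\EE[\varphi(x)x]|^2\le\frac12\Var\varphi$ and $\Var\EE[\varphi\mid Y_t]\le\eta(t)\Var\varphi$. Take $\varphi$ affine in the first inequality, and pass to the adjoint operator in the second. It follows that a regular measure satisfies
\begin{equation}\label{eq:maxcor}
\Sigma_\mu\preceq\Id/2
\qquad\text{and}\qquad
\Var\EE[f\mid x]\le\eta(t)\Var f
\end{equation}
for every square-integrable, possibly vector-valued, function $f$ of $(Y_s)_{s\le t}$, where $t\le1/2$.

Regular measures come from the continuous concave functional
$$
\Phi(\nu)=\Tr\Sigma_\nu+\sum_{j\ge1}\frac{2^j}{j^2}\,I_\nu(2^{-j}).
$$
By \eqref{eq:immse}, $I_\nu(t)\le\frac t2\Tr\Sigma_\nu$, so $0\le\Phi(\nu)\le2\Tr\Sigma_\nu$. The next lemma is a form of the link between strong data processing inequalities and concave envelopes; see~\cite{ag,agkn}.

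\begin{lem}\label{lem:variational}
Let $X\subseteq\RR^d$ be finite and let $\ell$ be a linear functional of measures on $X$. If $\mu$ maximizes $H-\Phi-\ell$ among probability measures on $X$, then $\mu$ is regular.
\end{lem}

\begin{proof}
Put
$$
\Delta(\nu)=|m_\nu-m_\mu|^2+\sum_{j\ge1}\frac{2^j}{j^2}\,\KL{P^\nu_{2^{-j}}}{P^\mu_{2^{-j}}}.
$$
This is finite, since $\KL{P_t^\nu}{P_t^\mu}\le t\operatorname{diam}(X)^2/2$. The usual decompositions of variance and of mutual information give $\Phi(\nu)=\sum_x\nu(x)\Delta(\delta_x)-\Delta(\nu)$. Moving mass $\varepsilon$ to a point outside $\supp\mu$ would therefore raise $\Phi+\ell$ by at most a fixed multiple of $\varepsilon$, while raising $H$ by $(1+o(1))\varepsilon\log(1/\varepsilon)$. Hence $\supp\mu=X$, and for some $b\colon X\to\RR$ we can write
$$
(H-\Phi-\ell)(\nu)=\sum_x\nu(x)b(x)-\KL\nu\mu+\Delta(\nu).
$$
By maximality, $\sum_x(\nu(x)-\mu(x))b(x)+\Delta(\nu)\le\KL\nu\mu$. The right side vanishes to second order at $\mu$, and $\Delta\ge0$, so $b$ is constant. Thus $\Delta(\nu)\le\KL\nu\mu$. This gives the required inequalities at the times $2^{-j}$, and data processing gives the others.
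\end{proof}

We use this lemma twice. First we find one regular measure that lives on a thin spherical shell.

\begin{lem}\label{lem:model}
Let $X$ be a nonempty finite subset of a ball of radius $\sqrt N$, where $N\ge1$. There are a regular measure $\mu$ with $\supp\mu\subseteq X$, a point $c$ and an integer $r\ge0$ such that
$$
\log|\supp\mu|\ge\log|X|-4N,\qquad |m_\mu-c|=O(1),\qquad r\le|x-c|^2<r+1\ \text{ on }\supp\mu .
$$
\end{lem}

We call such a $\mu$ a \emph{model} of $X$. For any $\nu$ supported on this shell, expanding $|x-m_\nu|^2$ around $c$ shows that
\begin{equation}\label{eq:norms}
\Sigma_\nu\preceq\Lambda\Id\quad\Longrightarrow\quad \sd_\nu\bigl(|x-m_\nu|^2\bigr)\le1+2\sqrt\Lambda\,|m_\nu-c| .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
Maximize $H(\mu)-\Phi(\mu)-r$ over all $c\in\RR^d$, all integers $r\ge0$ and all measures $\mu$ on $\{x\in X:r\le|x-c|^2<r+1\}$. The maximum exists because $X$ has finitely many subsets and only bounded $r$ can compete. The uniform measure on the most populated shell around the centre of the ball shows that the maximum is at least $\log|X|-\log(N+1)-3N$. Hence $H(\mu)\ge\log|X|-4N$, and $\mu$ is regular by Lemma~\ref{lem:variational}.

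Put $b=|m_\mu-c|$ and $Z=\lfloor|x-m_\mu|^2\rfloor$. Then $\EE Z\le\EE|x-c|^2-b^2\le r+1-b^2$. By \eqref{eq:maxcor} and \eqref{eq:norms}, the integer variable $Z$ has standard deviation $O(1+b)$, so $H(Z)\le\log(1+b)+O(1)$. For each value $z$, the centre $m_\mu$, the integer $z$ and the measure $\mu_{\{Z=z\}}$ form a competitor. Since $\Phi$ is concave, their average value is at least $H(\mu)-H(Z)-\Phi(\mu)-(r+1-b^2)$. Maximality gives $b^2\le1+H(Z)$, so $b=O(1)$.
\end{proof}

Next we split an arbitrary measure into regular pieces.

\begin{lem}\label{lem:mixture}
For every $\Lambda>0$, every measure $\pi$ is the average of a random $\Lambda$-regular measure $\nu$, taking finitely many values, such that
$$
\EE\bigl[\,|m_\nu-m_\pi|^2+u_\nu(4/\Lambda)\bigr]\le4u_\pi(8/\Lambda).
$$
\end{lem}

\begin{proof}
We may assume that $\Lambda=1$ and $m_\pi=0$. Consider the concave envelope of $H-\Phi$ on the simplex of measures on $\supp\pi$. By Carath\'eodory's theorem, its value at $\pi$ is $\EE(H-\Phi)(\nu)$ for some finite mixture $\pi=\EE\nu$. As $\pi$ is an interior point, the envelope has a supporting affine function at $\pi$, and this function must agree with $H-\Phi$ at every value of $\nu$. So every value of $\nu$ is regular by Lemma~\ref{lem:variational}.

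By \eqref{eq:immse}, $\Phi$ is a linear functional minus $\Psi(\nu)=|m_\nu|^2+\sum_j2^jj^{-2}K_\nu(2^{-j})$. The function $K_\nu$ is convex, with $K_\nu(0)=0$ and $K_\nu'(0)=|m_\nu|^2/2$. Hence $0\le\Psi(\nu)\le(2+\sum_jj^{-2})K_\nu(8)/8\le K_\nu(8)/2$. Now
$$
\EE K_\nu(8)-K_\pi(8)\le H(\pi)-\EE H(\nu)\le\Phi(\pi)-\EE\Phi(\nu)\le\EE\Psi(\nu)\le\tfrac12\EE K_\nu(8).
$$
The first inequality says that $Y_8$ carries no more information about $\nu$ than $x$ does. The second holds by the choice of the mixture. Thus $\EE K_\nu(8)\le2K_\pi(8)\le8u_\pi(8)$. Finally, $K_\nu(8)\ge2(|m_\nu|^2+u_\nu(4))$ by \eqref{eq:immse}.
\end{proof}

\subsection{Tails of inner products}

The following estimate needs no regularity.

\begin{lem}\label{lem:tail}
Let $\pi$ be a measure, $t>0$ and $K=1+K_\pi(2t)$. There is a set $G\subseteq\supp\pi$ with $\pi(G)\ge1/2$ such that
$$
\pi\{x\in G:\ip xy\ge w\}\le e^{4K-tw/3}\qquad\text{for all }y\in G\text{ and }w\in\RR .
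$$
Consequently, $\EE e^{t\ip xy/6}\le e^{6K}$ for independent $x,y\sim\pi_G$.
\end{lem}

\begin{proof}
For any $\nu$, convexity gives $\log L_t^\nu(W_t)\ge\log L_t^\nu(Y_t)-t\ip{a_t}x$. Taking expectations with $x\sim\nu$ and using \eqref{eq:immse}, we get
\begin{equation}\label{eq:reverse}
\EE\log L_t^\nu(W_t)\ge-t\,\EE|a_t|^2\ge-2K_\nu(2t).
\end{equation}
Let $G$ consist of the points $y\in\supp\pi$ with $\EE\log^+L_\theta^\pi(\theta y+W_\theta)\le4K$ for both $\theta=t$ and $\theta=2t$. By \eqref{eq:logplus} and Markov's inequality, $\pi(G)\ge1/2$.

Fix $y\in G$ and $w$, and suppose that $A=\{x\in G:\ip xy\ge w\}$ has measure $e^{-s}>0$. Since $L_{2t}^{\pi_A}\le e^sL_{2t}^\pi$ and $A\subseteq G$, we have $K_{\pi_A}(2t)\le s+4K$. Also $L_t^\pi(ty+W_t)\ge e^{tw-s}L_t^{\pi_A}(W_t)$. Taking expected logarithms and using \eqref{eq:reverse} gives $4K\ge tw-s-2(s+4K)$, which is the first assertion. Integrating it bounds the exponential moment by $1+2e^{4K}\le e^{6K}$.
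\end{proof}

\section{Simplex-free sets}\label{sec:points}

We start with the usual proof of Ramsey's theorem, in the form that we need.

\begin{lem}\label{lem:ramsey}
Colour the pairs of points of $\supp\mu$. Let $\mathcal Q$ be a set of at most $q$ colours, and let $0<p\le1$. Suppose that whenever $\mu(A)\ge(p/q)^{kq}$, two independent samples from $\mu_A$ are distinct and have a colour in $\mathcal Q$ with probability at least $p$. Then some $k$ distinct points span only one colour.
\end{lem}

\begin{proof}
Start with $A_0=\supp\mu$. For $0\le i<kq$, averaging gives a point $x_i\in A_i$ and a colour $c_i\in\mathcal Q$ such that the set $A_{i+1}$ of points of $A_i\setminus\{x_i\}$ joined to $x_i$ in colour $c_i$ has measure at least $(p/q)\mu(A_i)$. Some $k$ of the colours $c_i$ agree, and the corresponding points are as required.
\end{proof}

\subsection{A local limit theorem}

Throughout this subsection, $\nu$ is a regular measure with mean zero. We drop the index $\nu$ from $\Sigma$, $\sigma$, $u$ and $P_t$. Restricting to the span of $\supp\nu$, we may assume that $\Sigma$ is diagonal, with entries $\lambda_i\in(0,1/2]$. Our goal is the following.

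\begin{prop}\label{prop:llt}
Suppose that $\sigma$ exceeds a large absolute constant and that $u(1/2)\le\sigma^{2.1}$. Put $M=\sigma^{1/100}$. There is a set $G_0$ with $\nu(G_0)\ge3/4$, on which $|x|^2\ge\sigma^2$, with the following property. If $A_0\subseteq G_0$ and $\nu(A_0)\ge\exp(-\sigma/\sqrt M)$, then independent $x,y\sim\nu_{A_0}$ satisfy
$$
\PP\bigl(|\ip xy|\le8\sigma/M\bigr)\ge\frac1{3M}.
$$
\end{prop}

Let $Q$ be the law of the process $(Y_t)$ when $x$ is drawn from $N(0,\Sigma)$ instead of $\nu$. Its marginal at time $t$ is $Q_t=N(0,t\Id+t^2\Sigma)$. We first show that $P_t$ is close to $Q_t$ for small $t$.

\begin{lem}\label{lem:clt}
Put $V=u(1/2)$. Then $\KL{P_t}{Q_t}=O(t^{2.4}V)$ for $0<t\le1/4$.
\end{lem}

\begin{proof}
Let $s\le\theta\le1/2$, and let $f=f(Y_s)$ be $\RR^d$-valued with mean zero. For fixed $x$, expand $f(sx+W_s)$ in Hermite polynomials of $W_s/\sqrt s$. Let $w_j$ be the squared norm of the part of degree $j$, averaged over $x$. The function $F=\EE[f\mid Y_\theta]=\EE[f\mid x,W_\theta]$ has squared norm $\sum_j(s/\theta)^jw_j$, and $\EE\ip fx=\EE\ip F{a_\theta}$. Hence, using \eqref{eq:maxcor} for the bound on $w_0$,
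\begin{equation}\label{eq:amplify}
\bigl(\EE\ip fx\bigr)^2\le u(\theta)\sum_{j\ge0}(s/\theta)^jw_j,
\qquad w_0\le\eta(s)\,\EE|f|^2 .
\end{equation}
Note that $\eta(s)=O(s^{0.96})$. Taking $f=a_s$ and $\theta=1/2$ gives $u(s)=O(s^{0.96}V)$ for all $s\le1/2$.

Now let $s\le1/4$, $\Gamma_s=\Sigma(\Id+s\Sigma)^{-1}$ and $f=a_s-\Gamma_sY_s$. Put $e(s)=\EE|f|^2$. Since $\Gamma_sY_s$ is the best linear estimator of $x$, we have $\EE fY_s^{\mathsf T}=0$. It follows that $\EE\ip fx=e(s)$ and $\EE ff^{\mathsf T}=\Gamma_s-\EE S_s\preceq\Id$. The Jacobian $\nabla f=S_s-\Gamma_s$ therefore satisfies $\|\EE\nabla f\|^2\le e(s)$ and $\Var\nabla f\le u'(s)$. By Gaussian integration by parts and \eqref{eq:maxcor},
$$
w_1=s\,\EE\bigl\|\EE[\nabla f\mid x]\bigr\|^2\le s\,e(s)+s\,\eta(s)u'(s).
$$
Taking $\theta=\sqrt s$ in \eqref{eq:amplify} yields
$$
e(s)^2=O(s^{0.48}V)\cdot\bigl(s^{0.96}e(s)+s^{2.46}u'(s)\bigr),
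\qquad\text{so}\qquad e(s)=O\bigl(s^{1.44}(V+u'(s))\bigr).
$$
Since $P_t$ and $Q_t$ have the same mean and covariance, $\KL{P_t}{Q_t}$ is the difference of their differential entropies. By \eqref{eq:immse}, this equals $\frac12\int_0^t(\Tr\Gamma_s-\EE\Tr S_s)\,ds=\frac12\int_0^te(s)\,ds$, which is $O(t^{1.44}(tV+u(t)))=O(t^{2.4}V)$.
\end{proof}

For a set $A$ of positive measure, let $f_t^A=dP_t^{\nu_A}/dQ_t$. The bridge property shows that $f_t^A(Y_t)$ is also the density of the whole path up to time $t$. In particular $f_\theta^A(Y_\theta)=\EE_Q[f_t^A(Y_t)\mid Y_\theta]$ for $\theta\le t$. The next lemma lets us discard a moderately rare event at time $t$, at the price of an exponentially rare event at time $\theta$.

\begin{lem}\label{lem:transfer}
Let $\nu(A)\ge e^{-s}$, $0<\theta<t\le1/2$ and $r=t/(8\theta)$. Suppose that $F\subseteq\RR^d$ satisfies
$$
P_t(F)\le\exp\bigl(-4-4\eta(t)(r+s)\bigr).
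$$
Then $f_\theta^A(z)\le2\,\EE_Q[(f_t^A\one_{F^c})(Y_t)\mid Y_\theta=z]$ for all $z$ outside a set of $P_\theta^{\nu_A}$-measure at most $e^{-r}$.
\end{lem}

\begin{proof}
Draw $x$ from $\nu_A$. The conditional expectation in the statement equals $f_\theta^A(z)\,\PP(Y_t\notin F\mid Y_\theta=z)$. So it suffices to show that $E=\{z:\PP(Y_t\in F\mid Y_\theta=z)>1/2\}$ satisfies $\PP(Y_\theta\in E)\le e^{-r}$.

Suppose not. Condition on $Y_\theta\in E$, and let $\pi$ and $R$ be the resulting laws of $x$ and $Y_t$. Then $R(F)>1/2$. Since $\pi\le e^{r+s}\nu$, regularity gives $\KL{P_t^\pi}{P_t}\le\eta(t)(r+s)$. Therefore
$$
P_t^\pi(F)\le\frac{\KL{P_t^\pi}{P_t}+1}{\log(1/P_t(F))}\le\frac14 .
$$
By the chain rule, the conditioned law of $W_\theta$ given $x$ has relative entropy at most $r$ with respect to $\gamma_\theta$, on average over $x\sim\pi$. The increment $W_t-W_\theta$ is unaffected by the conditioning. So \eqref{eq:lsi} gives $\KL R{P_t^\pi}\le r\theta/t=1/8$. By Pinsker's inequality, $R(F)\le P_t^\pi(F)+1/4\le1/2$, a contradiction.
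\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:llt}]
We use the three times
$$
\theta=M/\sigma,\qquad t_1=M^4/\sigma,\qquad t_2=M^9/\sigma=\sigma^{-0.91}.
$$
For $t\le t_2$, Lemma~\ref{lem:clt} gives $\KL{P_t}{Q_t}\le1$. As $\log(dQ_t/d\gamma_t)$ is quadratic, it follows that
$K_\nu(t)=\KL{P_t}{Q_t}+\KL{Q_t}{\gamma_t}\le1+t^2\sigma^2/4$.

\medskip\noindent\emph{Step 1: the set $G_0$.}
The function $f=\ip{Y_{1/2}}{\Sigma Y_{1/2}}$ has $\EE[f\mid x]=\ip x{\Sigma x}/4+\Tr\Sigma/2$ and $\EE\Var(f\mid x)=(\Tr\Sigma^3+\sigma^2)/2\le\sigma^2$. By \eqref{eq:maxcor}, $\Var\EE[f\mid x]\le\EE\Var(f\mid x)$. So $\ip x{\Sigma x}$ has mean $\sigma^2$ and variance at most $16\sigma^2$. By \eqref{eq:logplus} and the inequalities of Chebyshev and Markov, there is a set $G_0$ of measure at least $3/4$ on which
\begin{equation}\label{eq:good}
\ip x{\Sigma x}=\sigma^2+O(\sigma)
\qquad\text{and}\qquad
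\EE\bigl[\log^+L^\nu_{180\theta}(Y_{180\theta})\mid x\bigr]=O(M^2).
\end{equation}
On this set $|x|^2\ge2\ip x{\Sigma x}\ge\sigma^2$.

\medskip\noindent\emph{Step 2: a crude third moment.}
Let $A_0$ be as in the statement, and put $s=1+\sigma/\sqrt M$. By regularity and \eqref{eq:good},
$$
K_{\nu_{A_0}}(180\theta)\le\eta(180\theta)s+O(M^2)=O(M^2).
$$
Apply Lemma~\ref{lem:tail} to $\nu_{A_0}$ with $t=90\theta$. We obtain $A\subseteq A_0$ with $\nu(A)\ge\nu(A_0)/2\ge e^{-s}$, such that $\EE e^{15\theta\ip xy}\le e^{O(M^2)}$ for independent $x,y\sim\nu_A$. With independent $x_1,\ldots,x_6\sim\nu_A$, H\"older's inequality gives
$$
\EE_{\gamma_\theta}(L_\theta^{\nu_A})^6=\EE\exp\Bigl(\theta\sum_{i<j}\ip{x_i}{x_j}\Bigr)\le e^{O(M^2)} .
$$
A direct computation gives
$$
\EE_{\gamma_\theta}(d\gamma_\theta/dQ_\theta)^4=\prod_i(1+\theta\lambda_i)^{5/2}(1+5\theta\lambda_i)^{-1/2}\le e^{O(\theta^2\sigma^2)} .
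$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:third}
\EE_{Q_\theta}(f_\theta^A)^3=\EE_{\gamma_\theta}\bigl[(L_\theta^{\nu_A})^3(d\gamma_\theta/dQ_\theta)^2\bigr]\le e^{O(M^2)}.
\end{equation}

\medskip\noindent\emph{Step 3: a precise second moment.}
Let $F$ be the set where $\log(dP_{t_2}/dQ_{t_2})>2e^8$. By \eqref{eq:logplus}, $P_{t_2}(F)\le e^{-8}$. Since $\eta(t_2)M^5\le1$, Lemma~\ref{lem:transfer} applies to the whole support of $\nu$ at the times $t_1<t_2$. It shows that $dP_{t_1}/dQ_{t_1}=O(1)$ outside a set of $P_{t_1}$-measure at most $e^{-M^5/8}$.

Now let $F$ be the set where $f_{t_1}^A>\exp(2M^{3.6})$. Its $Q_{t_1}$-measure is at most $\exp(-2M^{3.6})$, so $P_{t_1}(F)\le\exp(-M^{3.6})$ by the previous paragraph. We have $\eta(t_1)(M^3+s)=O(M^{3.5}\log^2\sigma)$. Hence Lemma~\ref{lem:transfer} applies to $A$ at the times $\theta<t_1$. It gives
$$
f_\theta^A\le2g,\qquad\text{where}\quad g(z)=\EE_Q[(f_{t_1}^A\one_{F^c})(Y_{t_1})\mid Y_\theta=z],
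$$
outside a set $E$ with $\EE_{Q_\theta}[f_\theta^A\one_E]\le e^{-M^3/8}$.

Norms of functions are taken under $Q$ from now on. Under $Q$, for $t\le t'\le1/2$, corresponding coordinates of $Y_t$ and $Y_{t'}$ have squared correlation $\frac{t(1+t'\lambda_i)}{t'(1+t\lambda_i)}\le2t/t'$. The function $f_{t_1}^A\one_{F^c}$ has mean at most $1$ and is bounded by $\exp(2M^{3.6})$. So Nelson's inequality gives $\|g\|_2\le\|f_{t_1}^A\one_{F^c}\|_{1+2/M^3}\le\exp(4M^{0.6})$. Using \eqref{eq:third} and the Cauchy--Schwarz inequality on $E$, we obtain
$$
\|f_\theta^A\|_2^2\le4\exp(8M^{0.6})+\exp\bigl(-M^3/16+O(M^2)\bigr)\le\exp(M^{0.7}).
$$
For $t\le\theta/2$, Nelson's inequality and interpolation between $L^1$ and $L^2$ give $\|f_t^A\|_2\le\|f_\theta^A\|_{1+2t/\theta}\le\|f_\theta^A\|_2^{4t/\theta}$. For $\theta/2\le t\le\theta$, the same final bound follows from $\|f_t^A\|_2\le\|f_\theta^A\|_2$. Thus
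\begin{equation}\label{eq:second}
\|f_t^A\|_2^2\le\exp(4t\sigma M^{-0.3})\qquad\text{for all }0<t\le\theta .
\end{equation}

\medskip\noindent\emph{Step 4: the characteristic function.}
Let $h_\alpha$ be the orthonormal Hermite polynomials, indexed by multi-indices $\alpha$, and put $c_\alpha=\EE_{x\sim\nu_A}h_\alpha(\Sigma^{-1/2}x)$. Put $\beta_i(t)=t\lambda_i/(1+t\lambda_i)$. Their generating function shows that
$$
\EE\bigl[h_\alpha\bigl((t\Id+t^2\Sigma)^{-1/2}Y_t\bigr)\mid x\bigr]=\beta(t)^{\alpha/2}\,h_\alpha(\Sigma^{-1/2}x).
$$
By Parseval's identity,
\begin{equation}\label{eq:parseval}
\|f_t^A\|_2^2=\sum_\alpha\beta(t)^\alpha c_\alpha^2 .
\end{equation}
Fix a real $\xi$ with $0<|\xi|\le\theta/2$, and define $\rho_i\in(-1,1)$ by $\rho_i/(1+\rho_i^2)=\xi\lambda_i$. Then $\rho_i=\xi\lambda_i(1+O(\xi^2))$ and $|\rho_i|\le\beta_i(2|\xi|)$. Mehler's formula states that, for complex $|\omega|<1$,
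$$
\sum_{j\ge0}\omega^jh_j(a)h_j(b)=(1-\omega^2)^{-1/2}\exp\Bigl(\frac{2\omega ab-\omega^2(a^2+b^2)}{2(1-\omega^2)}\Bigr).
$$
Apply it in each coordinate with $\omega=\mathrm i\rho_i$, and average over independent $x,y\sim\nu_A$. Writing $x_i,y_i$ for their coordinates, we get
\begin{align*}
\sum_\alpha(\mathrm i\rho)^\alpha c_\alpha^2
&=\prod_i(1+\rho_i^2)^{-1/2}\cdot\EE\exp\Bigl(\mathrm i\xi\ip xy+\frac\xi2\sum_i\rho_i(x_i^2+y_i^2)\Bigr)\\
&=e^{\xi^2\sigma^2/2}\bigl(\EE e^{\mathrm i\xi\ip xy}+O(M^2/\sigma)\bigr),
\end{align*}
where the second line uses \eqref{eq:good}. By \eqref{eq:parseval}, the left side differs from $c_0^2=1$ by at most $\|f_{2|\xi|}^A\|_2^2-1$. Put $\varphi(v)=\EE e^{\mathrm iv\ip xy/\sigma}$. Then \eqref{eq:second} gives
\begin{equation}\label{eq:char}
\bigl|\varphi(v)-e^{-v^2/2}\bigr|\le e^{-v^2/2}\bigl(e^{8|v|M^{-0.3}}-1\bigr)+O(M^2/\sigma)\qquad\text{for }|v|\le M/2 .
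\end{equation}

The function $\psi(z)=(1-z^2)(\sin z/z)^4$ is at most $\one_{[-1,1]}$ and has integral $\pi/6$. Its Fourier transform $\widehat\psi(v)=\int\psi(z)e^{-\mathrm ivz}\,dz$ is continuous and supported on $[-4,4]$. By Fourier inversion, \eqref{eq:char} and dominated convergence, as $\sigma\to\infty$,
$$
\PP\bigl(|\ip xy|\le8\sigma/M\bigr)\ge\frac{8}{2\pi M}\int_{-M/2}^{M/2}\widehat\psi(8v/M)\varphi(v)\,dv=\frac{2\sqrt{2\pi}/3+o(1)}{M}\ge\frac4{3M}.
$$
The error is uniform in $\nu$ and $A$. Passing from $A$ to $A_0$ loses a factor of at most $4$.
\end{proof}

\begin{cor}\label{cor:simplex}
There is an absolute constant $C$ with the following property. Let $h>0$, and let $\nu$ be a regular measure such that $\sigma=\sigma_\nu$ satisfies
$$
\sigma\ge C\bigl(k(1+1/h)\bigr)^{400},\qquad u_\nu(1/2)\le\sigma^{2.1},\qquad\sd_\nu\bigl(|x-m_\nu|^2\bigr)\le\sigma^2 .
$$
Then $\supp\nu$ contains an $(h,k)$-simplex.
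\end{cor}

\begin{proof}
Translate so that $m_\nu=0$, and take $M$ and $G_0$ from Proposition~\ref{prop:llt}. By Chebyshev's inequality and averaging, there are $b\ge\sigma^2$ and $G_1\subseteq G_0$ such that $\nu(G_1)\ge\sigma^{-3}$ and $b\le|x|^2\le b+1$ on $G_1$. If $x,y\in G_1$ and $|\ip xy|\le8\sigma/M$, then $|x-y|^2=2b+O(\sigma/M)>0$. Such pairs use at most $q=O((1+1/h)\sigma/M)$ colours. Since
$$
kq\log(3Mq)+3\log\sigma=O\bigl(\sigma M^{-3/4}\log\sigma\bigr)\le\sigma/\sqrt M,
$$
Proposition~\ref{prop:llt} verifies the hypothesis of Lemma~\ref{lem:ramsey} for $\nu_{G_1}$ with $p=1/(3M)$.
\end{proof}

\subsection{Bounding the movement of the mean}

We now show that a model whose conditional mean moves far gives rise to a measure to which Corollary~\ref{cor:simplex} applies. The resulting bound depends on neither the dimension nor the diameter.

\begin{prop}\label{prop:movement}
Let $h\ge1$, and let $\mu$ be a model of a set with no $(h,k)$-simplex. Then $u_\mu(1/4)\le k^{O(1)}$.
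\end{prop}

\begin{proof}
Translate so that $m_\mu=0$, write $u=u_\mu$, and suppose that $u(1/4)\ge k^C$ for a large absolute constant $C$. We first find an interval on which $u$ at most doubles, by Borel's classical argument. Start at $t=1/4$, and replace $t$ by $t+2/\log^2u(t)$ as long as this more than doubles $u(t)$. The process stops because $u$ is bounded. All the steps, including the final rejected one, have total length at most $\sum_{j\ge0}2(\log u(1/4)+j\log2)^{-2}<1/4$. So there is $t_0\ge1/4$ such that, with $U=u(t_0)$ and $w=1/\log^2U$,
$$
t_0+2w\le1/2\qquad\text{and}\qquad u(t_0+2w)\le2U .
$$

Put $J=[t_0,t_0+w]$ and $\bar a=\frac1w\int_Ja_t\,dt$. Since $(a_t)$ is a martingale, $\Var\bar a\ge U$. By \eqref{eq:maxcor}, $\EE\Var(\bar a\mid x)\ge U/2$. For fixed $x$, the derivative of $\bar a$ with respect to the Brownian increment at time $r$ is $\frac1w\int_JS_t\one_{r\le t}\,dt$. The Poincar\'e inequality therefore gives
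$$
\frac U2\le\frac1{w^2}\int_J\int_J\min(s,t)\,\EE\ip{S_s}{S_t}\,ds\,dt\le\frac1{2w^2}\int_J\int_J\EE\ip{S_s}{S_t}\,ds\,dt .
$$
Put $\delta=w^2/4$. We have $\int_J\EE\|S_t\|^2dt\le U$ by \eqref{eq:immse}. So the pairs with $|s-t|\le\delta$ contribute at most $2\delta U=w^2U/2$ to the last double integral. Define
$$
T_t=\frac1w\int_{J\cap[t+\delta,\infty)}\EE[S_s\mid Y_t]\,ds .
$$
From now on $t$ is uniform on $J$, and expectations include the average over $t$. By the above, together with \eqref{eq:cap} and Jensen's inequality,
\begin{equation}\label{eq:persist}
\EE\ip{S_t}{T_t}\ge U/4,\qquad 0\preceq T_t\preceq\Id/\delta,\qquad\EE\|T_t\|^2\le U/w .
\end{equation}

\begin{claim*}
Let $\Lambda=1024/w^3$. There is a $\Lambda$-regular measure $\nu$ with $\supp\nu\subseteq\supp\mu$ and
$$
\sigma_\nu^2\ge\frac w{512}\bigl(U+|m_\nu|^2+u_\nu(4/\Lambda)\bigr).
$$
\end{claim*}

\begin{proof}[Proof of the claim]
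Suppose not. Fix $t$ and $Y_t$. Let $\pi$ be the conditional law of $x$, and put $v_t=u_\pi(8/\Lambda)$. Write $\pi=\EE_\nu\nu$ as in Lemma~\ref{lem:mixture}, so that $S_t=\EE_\nu[\Sigma_\nu+(m_\nu-a_t)(m_\nu-a_t)^{\mathsf T}]$. We have $\ip{\Sigma_\nu}{T_t}\le\frac8w\sigma_\nu^2+\frac w{32}\|T_t\|^2$, and the claimed inequality fails for every value of $\nu$. So Lemma~\ref{lem:mixture} and \eqref{eq:persist} give
$$
\ip{S_t}{T_t}\le\frac{U+|a_t|^2+4v_t}{64}+\frac w{32}\|T_t\|^2+\frac{4v_t}\delta .
$$
Now average over $t$ and $Y_t$. We have $\EE|a_t|^2\le2U$. Given $Y_t$, the later increments of $Y$ form a fresh observation of $x\sim\pi$, so
$$
\EE v_t=\frac1w\int_J\bigl(u(t+8/\Lambda)-u(t)\bigr)\,dt\le\frac{8U}{\Lambda w}=\frac{w^2U}{128}.
$$
Hence $\EE\ip{S_t}{T_t}\le U/16+U/32+U/8<U/4$, contradicting \eqref{eq:persist}.
\end{proof}

Take $\nu$ from the claim. Let $\tilde\nu$ be the law of $x/\sqrt\Lambda$ for $x\sim\nu$, and put $\sigma=\sigma_{\tilde\nu}=\sigma_\nu/\Lambda$. Both $\Lambda$ and $1/w$ are $O(\log^6U)$, so $\sigma\ge U^{0.4}$, and both are $O(\log^6\sigma)$. The claim now gives
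$$
u_{\tilde\nu}(1/2)\le u_\nu(4/\Lambda)/\Lambda\le512\Lambda\sigma^2/w\le\sigma^{2.1}
\qquad\text{and}\qquad|m_\nu|\le\sigma^{1.1}.
$$
Since $\mu$ is a model and $\Sigma_\nu\preceq\Lambda\Id$, \eqref{eq:norms} shows that $\sd_{\tilde\nu}(|x-m_{\tilde\nu}|^2)\le\sigma^2$. If $C$ is large, Corollary~\ref{cor:simplex} yields an $(h/\Lambda,k)$-simplex in $\supp\tilde\nu$. Scaling back gives an $(h,k)$-simplex in $\supp\mu$, a contradiction.
\end{proof}

\subsection{The structure of a large simplex-free set}

Both theorems follow from the next statement. From now on $B=k^{C_0}$, where $C_0$ is a sufficiently large absolute integer.

\begin{prop}\label{prop:structure}
Let $h,N\ge1$. Let $X$ be a finite subset of a ball of radius $\sqrt N$ with no $(h,k)$-simplex, and suppose that $\log|X|>4N+B^5$. Then there are a regular measure $\mu$ with $\supp\mu\subseteq X$, and a set $G\subseteq\supp\mu$ with $\mu(G)\ge1/4$, such that $m=m_\mu$ and $\tau=\Tr\Sigma_\mu$ satisfy:
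\begin{enumerate}
\item[\textup{(i)}] $\sigma_\mu\le B$ and $\tau\ge B^3$;
\item[\textup{(ii)}] $\bigl||x-m|^2-\tau\bigr|\le B$ for all $x\in G$;
\item[\textup{(iii)}] $\mu\{x\in G:\ip{x-m}{y-m}\ge w\}\le e^{B-w/24}$ for all $y\in G$ and $w\in\RR$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu$ be a model of $X$, translated so that $m=0$. By Proposition~\ref{prop:movement} and \eqref{eq:immse}, both $u_\mu(1/4)$ and $K_\mu(1/4)$ are at most $k^{O(1)}$. Lemma~\ref{lem:tail} with $t=1/8$ gives a set of measure at least $1/2$ satisfying (iii). By \eqref{eq:norms} and Chebyshev's inequality, a subset $G$ of measure at least $1/4$ also satisfies (ii).

Comparison with the best linear estimator gives $u_\mu(t)\ge\Tr\bigl(t\Sigma_\mu^2(\Id+t\Sigma_\mu)^{-1}\bigr)$. Hence $\sigma_\mu^2\le5u_\mu(1/4)\le B^2$. Finally, suppose that $\tau<B^3$. The shell in Lemma~\ref{lem:model} has $r\le\tau+O(1)$, so the pairs in $\supp\mu$ use at most $q=5B^3$ colours. By Ramsey's theorem, $\log|\supp\mu|\le kq\log q\le B^5$. This contradicts the assumption on $|X|$.
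\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
It suffices to treat finite sets. Dilating by $\sqrt{B/h}$ gives a set $X$ with no $(B,k)$-simplex in a ball of radius $\sqrt N$, where $N=B/h$. We show that $\log|X|\le4N+B^5$. Otherwise, apply Proposition~\ref{prop:structure} and translate so that $m=0$.

For independent $x,y\sim\mu_G$, integrating (iii) gives $\EE e^{\ip xy/48}\le5e^B$. All moments $\EE\ip xy^j=\|\EE x^{\otimes j}\|^2$ are nonnegative, so the same bound holds for $\EE e^{-\ip xy/48}$. If $\mu_G(A)\ge(2B)^{-kB}$, it follows that independent $x,y\sim\mu_{A\cap G}$ satisfy
$$
\PP\bigl(|\ip xy|\ge B^2/8\bigr)\le(2B)^{2kB}\cdot10e^{B-B^2/384}\le1/2 .
$$
By (i) and (ii), the remaining pairs have $\bigl||x-y|^2-2\tau\bigr|\le2B+B^2/4$. So they consist of distinct points and use at most $B$ colours. Lemma~\ref{lem:ramsey} with $p=1/2$ and $q=B$ gives a $(B,k)$-simplex, a contradiction.
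\end{proof}

\section{From points back to sets}\label{sec:sets}

For set families we can replace the last use of Ramsey's theorem by a more efficient argument. A \emph{$p$-random set} contains each element of the ground set independently with probability $p$. We need the spread lemma of~\cite{alwz,fknp}, in the form stated by Mossel, Niles-Weed, Sun and Zadik~\cite{mnsz}.

\begin{lem}[Spread lemma]\label{lem:spread}
There is an absolute constant $C$ with the following property. Let $b\ge2$ and $R>1$. Let $T$ be a random set of size at most $b$ with $\PP(S\subseteq T)\le R^{-|S|}$ for every $S$. If $p\ge C(\log b)/R$, then a $p$-random set contains a possible value of $T$ with probability at least $0.9$.
\end{lem}

When large intersections are rare, one preliminary round replaces $b$ by a quantity independent of the size of the sets. This idea is due to Kahn, Narayanan and Park~\cite{knp}; see also Spiro~\cite{spiro}. We follow the planting argument of~\cite{mnsz}.

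\begin{lem}\label{lem:disjoint}
Let $\pi$ be a probability measure on $\ell$-element sets, where $\ell\ge1$. Suppose that $\pi\{x:S\subseteq x\}\le B^{-4|S|}$ for every $S$, and that $\pi\{x:|x\cap y|\ge j\}\le B^{-3j}$ for all $y\in\supp\pi$ and $j\ge B^3$. Then $\supp\pi$ contains $k$ pairwise disjoint sets.
\end{lem}

\begin{proof}
Put $p=1/(4k)\ge1/B$. Let $x\sim\pi$, let $V$ be an independent $p$-random set, and put $Z(Y)=p^{-\ell}\pi\{y:y\subseteq Y\}$. Then $Z$ is the density of the law of $x\cup V$ with respect to that of $V$. Hence $\PP(Z(x\cup V)\le1/10)\le1/10$. Draw $x'$ from $\pi$ conditioned on being contained in $x\cup V$. Given $x$, a set $y$ lies in $x\cup V$ with probability $p^{\ell-|x\cap y|}$. Therefore
$$
\PP\bigl(|x\cap x'|\ge B^3\bigr)\le\frac1{10}+10\,\EE\sum_{y:\,|x\cap y|\ge B^3}\pi(y)p^{-|x\cap y|}\le\frac1{10}+10\sum_{j\ge B^3}B^{-2j}\le\frac18 .
$$
The set $T=x'\setminus V$ is contained in $x\cap x'$. So with probability at least $3/4$, the set $V$ satisfies $\PP(|T|\le B^3\mid V)\ge1/2$. Fix such a $V$ and condition on $|T|\le B^3$. Since $T\subseteq x$, and $x$ was independent of $V$, each nonempty $S$ is now contained in $T$ with probability at most $2B^{-4|S|}\le B^{-3|S|}$. By Lemma~\ref{lem:spread}, a second $p$-random set $V'$ contains a possible value of $T$ with probability at least $0.9$. In that case $V\cup V'$ contains a member of $\supp\pi$.

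Thus a $\frac1{2k}$-random set contains a member of $\supp\pi$ with probability more than $1/2$. In a uniformly random partition of the ground set into $2k$ parts, the expected number of parts containing a member therefore exceeds $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
Let $\mathcal F$ be a family of $n$-element sets with no weak $k$-sunflower. The Erd\H{o}s--Rado lemma~\cite{er} gives $|\mathcal F|\le n!(k-1)^n$, which suffices if $n\le B^5$. So assume that $n>B^5$, and put $h=100\log B$. We show that $\log|\mathcal F|\le5hn$.

Suppose not, and identify sets with vectors in $\{0,1\}^d$. The dilate $\sqrt h\,\mathcal F$ has no $(h,k)$-simplex, so Proposition~\ref{prop:structure} applies to it with $N=hn$. Undoing the dilation, and using $16\le h\le B$, we obtain a measure $\mu$ on $\mathcal F$ with mean $m$ and $\sigma_\mu\le B$, a number $\tau\ge B^2$, and a set $G$ with $\mu(G)\ge1/4$ on which $\bigl||x-m|^2-\tau\bigr|\le B$. They satisfy
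\begin{equation}\label{eq:sets}
h|m_\nu-m|^2\le\KL\nu\mu
\qquad\text{and}\qquad
\mu\{x\in G:\ip{x-m}{y-m}\ge w\}\le e^BB^{-4w}
\end{equation}
for all $\nu$ on $\supp\mu$, all $y\in G$ and all $w\ge0$.

Exchange $0$ and $1$ in every coordinate $i$ with $m_i>1/2$. This is an isometry, so all the above properties persist, and now $m_i\le1/2$ for every $i$. The diagonal entries of $\Sigma_\mu$ are $m_i(1-m_i)\ge m_i/2$, so $|m|\le2B$. Since $\Sigma_\mu\preceq\Id/(2h)$, Chebyshev's inequality gives $|\ip{x-m}m|\le B$ outside a set of measure at most $2/h\le1/8$. On the rest of $G$, the size of the set $x$, which is
$$
|x-m|^2+2\ip{x-m}m+|m|^2,
$$
lies within $3B$ of $\tau+|m|^2\ge B^2$. So this part of $G$ has a subset $G'$ with $\mu(G')\ge B^{-2}$ whose members all have the same size $\ell\ge1$.

We check that $\pi=\mu_{G'}$ satisfies the hypotheses of Lemma~\ref{lem:disjoint}. Conditioning $\mu$ on $S\subseteq x$ moves its mean by squared distance at least $|S|/4$. By \eqref{eq:sets}, every nonempty $S$ therefore has
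$$
\pi\{x:S\subseteq x\}\le B^2e^{-h|S|/4}\le B^{-4|S|}.
$$
For $x,y\in G'$ we have $|x\cap y|\le\ip{x-m}{y-m}+2B+|m|^2\le\ip{x-m}{y-m}+5B^2$. So for $j\ge B^3$, \eqref{eq:sets} gives
$$
\pi\{x:|x\cap y|\ge j\}\le B^2e^BB^{-4(j-5B^2)}\le B^{-3j}.
$$
By Lemma~\ref{lem:disjoint}, $G'$ contains $k$ pairwise disjoint sets of size $\ell$. They are distinct and equidistant. Undoing the isometry gives $k$ equidistant members of $\mathcal F$, which form a weak $k$-sunflower. This contradiction completes the proof.
\end{proof}

\section{Concluding remarks}

Three of the four conjectures in the introduction are now theorems. The remaining one, the Erd\H{o}s--Rado conjecture, is not settled by our argument. Lemma~\ref{lem:disjoint} does produce disjoint sets, but Corollary~\ref{cor:simplex} equalizes the intersection sizes near their \emph{typical} value. A sunflower requires the number of elements lying in at least two, but not all, of the sets to take its \emph{smallest} possible value. A local limit theorem gives no information there.

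We have not tried to optimize the constant in Theorem~\ref{thm:set}, and the proof gives a large one. It is natural to ask whether the bound can be lowered to $(Ck)^n$. In Theorem~\ref{thm:points} the dependence on $k$ is further from the lower bound $(k-1)^{\lfloor1/h\rfloor}$, and it would be interesting to know whether $k^{O(1/h)}$ points always suffice.

\end{document}
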